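\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\renewcommand{\epsilon}{\varepsilon}

\title{Symplectic embeddings between four-dimensional monotone toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For symplectic embeddings into concave toric domains, ECH capacities are known to be sharp only in special cases. We prove that they are sharp up to a universal constant, on the larger class of monotone toric domains. That is, there is a constant $C$ such that if $X$ is a finite disjoint union of compact monotone toric domains, $Y$ is a monotone toric domain, and $c_k(X)\le c_k(Y)$ for all $k$, then $X$ symplectically embeds into $CY$. An equivalent criterion compares the volumes that lie at a given distance from the coordinate axes. We also show: (1) ECH capacities compute the coarse symplectic Banach-Mazur distance on this class with bounded error; (2) for ball packings of concave toric domains any $C>2$ works; and (3) for star-shaped toric domains no constant works.
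\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{ECH capacities}

If $X=(X,\omega)$ is a symplectic four-manifold and $\lambda>0$, we write $\lambda X$ for $(X,\lambda\omega)$. Hutchings \cite{qech} assigned to $X$ a nondecreasing sequence of numbers $c_k(X)\in[0,\infty]$, indexed by $k\ge0$, called its ECH capacities. We use the following properties, see \cite{qech} and \cite[\S1]{concave}.
\begin{description}
\item{(Monotonicity)} A symplectic embedding $X\to Y$ forces $c_k(X)\le c_k(Y)$.
\item{(Conformality)} $c_k(\lambda X)=\lambda c_k(X)$.
\item{(Disjoint union)} $c_k(X\sqcup Y)=\max_{i+j=k}\left(c_i(X)+c_j(Y)\right)$.
\item{(Exhaustion)} $c_k(X)$ is the supremum of $c_k$ over compact subdomains of $X$.
\item{(Balls)} Let $B(a)=\{z\in\C^2\mid\pi|z|^2\le a\}$. Then
\begin{equation}
\label{eqn:balls}
c_k\left(\coprod_i B(a_i)\right)=\max\left\{\sum_ia_id_i\;\bigg|\;d_i\in\Z_{\ge0},\ \sum_i\frac{d_i^2+d_i}{2}\le k\right\}.
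\end{equation}
\end{description}

A basic question is to what extent the converse of Monotonicity holds. It holds, after an arbitrarily small enlargement of the target, when $X$ and $Y$ are ellipsoids \cite{mcd}. More generally it holds when $X$ is a concave toric domain and $Y$ is a convex one \cite{cg}. It fails for polydisks $X$, see for example \cite{beyond}.

Much less is known when the target is concave. Choi, Cristofaro-Gardiner, Frenkel, Hutchings and Ramos \cite{concave} computed the ECH capacities of all concave toric domains. They proved sharpness for a single ball, and for certain ellipsoids and ball packings in the union of an ellipsoid and a cylinder. Further obstructions to embeddings between toric domains appear in \cite{gh,ghr}, and recently in \cite{coyne,liang,mst}. In this paper we prove a converse of Monotonicity which applies to every concave target, at the price of a universal constant.

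\subsection{Monotone toric domains}

A subset $\Omega$ of the quadrant $[0,\infty)^2$ determines the toric domain
\[
X_\Omega=\left\{z\in\C^2\;\big|\;(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\right\},
\]
and $X_{\lambda\Omega}$ is symplectomorphic to $\lambda X_\Omega$.

\begin{definition}
A {\em monotone region\/} is a nonempty set $\Omega\subset[0,\infty)^2$ which is the closure of its interior, and which contains the rectangle $[0,x]\times[0,y]$ whenever it contains $(x,y)$. We then call $X_\Omega$ a {\em monotone toric domain\/}.
\end{definition}

We require neither smoothness nor boundedness. Examples are the ellipsoid $E(a,b)$, where $\Omega=\{x/a+y/b\le1\}$, and the polydisk $P(a,b)$, where $\Omega=[0,a]\times[0,b]$. The {\em concave toric domains\/} are also monotone. For these, $\Omega$ is the region under a continuous, convex, strictly decreasing function $f:[0,a]\to\R$ with $f(a)=0$. Such a domain is {\em rational\/} when $f$ is piecewise linear with rational slopes. Monotone toric domains were introduced by Gutt, Hutchings and Ramos \cite{ghr}, who showed that every dynamically convex toric domain in $\R^4$ is monotone.

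Our main result is the following.

\begin{theorem}
\label{thm:main}
There is a universal constant $C$ with the following property. Let $X$ be a finite disjoint union of compact monotone toric domains, and let $Y$ be a monotone toric domain. If $c_k(X)\le c_k(Y)$ for all $k$, then there exists a symplectic embedding $X\to CY$.
\end{theorem}

The closest precedent is the theorem of Guth \cite{guth}, which determines embeddings between polydisks of a given dimension up to a constant. There, two invariants suffice: the smallest factor and the volume. Here the problem remains infinite-dimensional after constants are ignored, because a toric domain can have independent features at arbitrarily many scales.

\subsection{Thick volumes}

The link between capacities and embeddings is an elementary function.

\begin{definition}
If $X=X_\Omega$ is a monotone toric domain and $t>0$, the {\em thick volume\/} of $X$ at scale $t$ is
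\[
V_X(t)=V_\Omega(t)=\op{Area}\{(x,y)\in\Omega\mid x\ge t,\ y\ge t\}.
\]
For a disjoint union we add the thick volumes of the components.
\end{definition}

This is a nonincreasing function of $t$, and $V_{\lambda\Omega}(t)=\lambda^2V_\Omega(t/\lambda)$. It is not defined in symplectically invariant terms. Nevertheless it determines all of the ECH capacities, uniformly in $k$ and in the domain:

\begin{proposition}
\label{prop:formula}
If $Y$ is a monotone toric domain and $k\ge1$, then
\[
\frac12\inf_{t>0}\left(kt+\frac{V_Y(t)}{t}\right)\;\le\;c_k(Y)\;\le\;18\inf_{t>0}\left(kt+\frac{V_Y(t)}{t}\right).
\]
\end{proposition}

Theorem~\ref{thm:main} follows, with $C=36C_1$, from the two parts of the next result.

\begin{theorem}
\label{thm:thick}
There is a universal constant $C_1$ such that for $X$ and $Y$ as in Theorem~\ref{thm:main}:
\begin{description}
\item{(a)} If $c_k(X)\le c_k(Y)$ for all $k$, then $V_X(t)\le V_{36Y}(t)$ for all $t>0$.
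\item{(b)} If $V_X(t)\le V_Y(t)$ for all $t>0$, then $X$ symplectically embeds into $C_1Y$.
\end{description}
\end{theorem}

So up to a constant there is exactly one obstruction at each scale: the thick part of the source must not have more volume than the thick part of the target.

\subsection{Examples and first applications}

Consider the coarse symplectic Banach-Mazur distance, in the form
\[
d(X,Y)=\inf\left\{\log\lambda\;\big|\;\lambda\ge1,\ X\text{ embeds into }\lambda Y\text{ and }Y\text{ embeds into }\lambda X\right\}.
\]
Distances of this kind were proposed by Ostrover and Polterovich, see \cite{usher}. Lower bounds on them were used in \cite{dgrz} to find dynamically convex domains far from all convex ones, and in \cite{largescale} to find quasi-flats. Theorem~\ref{thm:main}, together with Monotonicity and Conformality, gives matching bounds on both sides.

\begin{corollary}
\label{cor:distance}
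If $X$ and $Y$ are compact monotone toric domains, then
\[
0\;\le\;d(X,Y)-\sup_{k\ge1}\left|\log\frac{c_k(X)}{c_k(Y)}\right|\;\le\;\log C.
\]
\end{corollary}

In particular, if two such domains have the same ECH capacities, then every symplectic capacity takes values on them that differ by a factor of at most $C$. For this class, this is a coarse answer to the question in \cite{chls} of which capacities generate all the others.

Next consider the union of a ball and a cylinder studied in \cite{concave}, namely
\[
Z(a,b)=B(b)\cup\{\pi|z_2|^2\le a\},\qquad 0<a<b.
\]
For this target a single number decides the embedding problem up to a constant.

\begin{corollary}
Let $X$ be as in Theorem~\ref{thm:main}. If $V_X(a)\le b^2$, then $X$ symplectically embeds into $8C_1Z(a,b)$. If $X$ symplectically embeds into $Z(a,b)$, then $V_X(36a)\le(36b)^2$.
\end{corollary}

\begin{proof}
The thick volume of $Z(a,b)$ is infinite for $t<a$, and equals $\max(b-2t,0)^2/2$ for $t\ge a$. The second claim therefore follows from Theorem~\ref{thm:thick}(a). For the first, suppose that $t\ge8a$ and $V_X(t)>0$. Then one of the regions defining $X$ contains $[a,t]^2$, so $t\le a+b\le2b$. Hence $V_X(t)\le b^2\le V_{8Z(a,b)}(t)$, and Theorem~\ref{thm:thick}(b) applies.
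\end{proof}

The next two examples show that neither the constant nor the monotonicity hypothesis can be dropped from Theorem~\ref{thm:main}.

\begin{example}
\label{ex:notone}
We must have $C\ge6/5$, even if $X$ and $Y$ are both concave.
\end{example}

\begin{proof}
Let $X=E(2,3)$, and let $Y$ be given by the quadrilateral with vertices $(0,0)$, $(4,0)$, $(1,1)$, $(0,2)$. Both have weight expansion $(2,1,1)$, so their ECH capacities agree by Theorem~\ref{thm:weights} below. Now $X$ contains $P(6/5,6/5)$, while $\lambda Y$ lies in $\{\min_i\pi|z_i|^2\le\lambda\}$. Gutt and Hutchings \cite{gh} proved that $P(\delta,\delta)$ embeds into the latter set only if $\delta\le\lambda$.
\end{proof}

\begin{example}
\label{ex:star}
For $0<\epsilon<1$, let $X_\epsilon$ be the star-shaped toric domain with region $\{(x,y)\in[0,1]^2\mid|x-y|\le\epsilon\}$. Then $c_k(X_\epsilon)\le c_k(B(8\sqrt\epsilon))$ for all $k$, but $X_\epsilon$ does not symplectically embed into $B(c)$ for any $c<2$.
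\end{example}

\begin{proof}
The complement of the region in $[0,1]^2$ contains two triangles of size $1-\epsilon$, in the sense of \S\ref{sec:lower}. So $P(1,1)$ contains two disjoint open balls of capacity $1-\epsilon$ which miss $X_\epsilon$. By \cite{qech}, the domains $P(1,1)$ and $B(1)\sqcup B(1)$ both have capacities $p_l=\lceil2\sqrt{l+1}\rceil-2$. Hence $c_k(X_\epsilon)+(1-\epsilon)p_l\le p_{k+l}$ for all $l$.

Take $l=m^2$ with $m\ge1$. Then $p_l=2m-1$ and $p_{k+l}\le2m-1+k/m$, so
\[
c_k(X_\epsilon)\le k/m+2m\epsilon.
\]
For $k\ge1$, the choice $m=\lceil\sqrt{k/\epsilon}\,\rceil$ gives $c_k(X_\epsilon)\le5\sqrt{k\epsilon}$. Since $c_k(B(1))\ge\sqrt{k/2}$, the first claim follows.

The domain $X_\epsilon$ is contractible and contains the Lagrangian torus over $(1,1)$. So under any symplectic embedding into $\C^2$, all disks with boundary on the image of this torus have integer area. By Cieliebak and Mohnke \cite{cm}, a Lagrangian torus in $B(c)$ bounds a disk with area in $(0,c/2]$. Thus $c\ge2$.
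\end{proof}

\subsection{Application to ball packings}

When the source is a union of balls, a different argument gives a small constant.

\begin{theorem}
\label{thm:packing}
Let $Y$ be a concave toric domain or a finite disjoint union of balls. If
\[
c_k\left(\coprod_{i=1}^nB(a_i)\right)\le c_k(Y)
\]
for all $k$, then $\coprod_iB(a_i)$ symplectically embeds into $\lambda Y$ for every $\lambda>2$. For targets that are disjoint unions of balls, the number $2$ cannot be lowered.
\end{theorem}

\begin{remark}
We do not obtain an exact criterion for embeddings into concave toric domains. The constant produced by our proof of Theorem~\ref{thm:main} is very large, and we do not know the best one. We also do not know the best constant in Theorem~\ref{thm:packing} for connected targets.
\end{remark}

\subsection{The rest of the paper}

In \S\ref{sec:bounds} we estimate the capacities, and prove Proposition~\ref{prop:formula} and Theorem~\ref{thm:thick}(a). The embeddings of Theorem~\ref{thm:thick}(b) are built in \S\ref{sec:construction}. Theorem~\ref{thm:packing} is proved in \S\ref{sec:packing}.

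\section{The bounds on the capacities}
\label{sec:bounds}

We will use the following observation several times.
\begin{equation}
\label{eqn:interior}
\text{If $\lambda>1$, then $\lambda\Omega$ is a neighborhood of $\Omega$ in $[0,\infty)^2$.}
\end{equation}
Here $\Omega$ is any monotone region. Indeed, given $p\in\Omega$, choose an interior point $q$ of $\Omega$ close to $p$. Then both coordinates of $\lambda q$ exceed those of $p$.

\subsection{The lower bound}
\label{sec:lower}

A {\em triangle of size $b$\/} is an open triangle in the quadrant obtained from $\{x,y>0,\ x+y<b\}$ by an element of $SL_2(\Z)$ and a translation. If $T$ is such a triangle, then $\op{int}B(b)$ symplectically embeds into $X_T$. This is due to Traynor \cite{traynor}, see \cite[Lem.\ 1.8]{concave}.

Let $N_X(s)$ be the number of pairs of positive integers $(i,j)$ with $(is,js)\in\Omega$, summed over the components $X_\Omega$ of $X$. The next lemma is the usual lower bound from a packing by small cubes, as in \cite{qech,boundaries}.

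\begin{lemma}
\label{lem:lower}
Let $X$ be a finite disjoint union of monotone toric domains, and let $s>0$. Then $V_X(s)\le s^2N_X(s)$, and $c_k(X)\ge ks$ whenever $k\le N_X(s)$.
\end{lemma}

\begin{proof}
A point of $\Omega$ with both coordinates at least $s$ lies in a square $[is,is+s)\times[js,js+s)$ with $i,j\ge1$, and then $(is,js)\in\Omega$. This proves the first claim.

If $(is,js)\in\Omega$, then $\Omega$ contains the square $(is-s,is)\times(js-s,js)$. These squares are disjoint, and each contains a triangle of size $s$. So if $k\le N_X(s)$, then $X$ contains $k$ disjoint open balls of capacity $s$. Now use Monotonicity and \eqref{eqn:balls}.
\end{proof}

\subsection{The upper bound}

For $b,t>0$ define
\[
\phi_t(b)=\max_{d\in\Z_{\ge0}}\left(bd-t\,\frac{d^2+d}{2}\right).
\]
This is nondecreasing in $b$. It follows from \eqref{eqn:balls} that
\begin{equation}
\label{eqn:legendre}
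\sup_{k\ge0}\left(c_k\left(\coprod_iB(b_i)\right)-kt\right)=\sum_i\phi_t(b_i).
\end{equation}
We also have
\begin{equation}
\label{eqn:phi}
\phi_t(b)=0\ \text{ if }b\le t,\qquad\text{and}\qquad\frac{b(b-t)}{2t}\le\phi_t(b)\le\frac{b^2}{2t}\ \text{ for all }b.
\end{equation}
For the lower bound take $d=\lfloor b/t\rfloor$. For the upper bound, maximize $bd-td^2/2$ over real $d$.

Our upper bound rests on the weight formula for concave toric domains.

\begin{theorem}[{\cite[Thm.\ 1.4 and \S1.3]{concave}}]
\label{thm:weights}
Let $X_\Omega$ be a rational concave toric domain, with weight expansion $(b_1,\ldots,b_m)$. Then $\Omega$ contains disjoint triangles of sizes $b_1,\ldots,b_m$, and $c_k(X_\Omega)=c_k(\coprod_iB(b_i))$ for all $k$.
\end{theorem}

\begin{lemma}
\label{lem:upper}
If $X_\Omega$ is a monotone toric domain, then for all $k\ge0$ and $t>0$,
\[
c_k(X_\Omega)\le18kt+\frac{2V_\Omega(t)}{t}.
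\]
\end{lemma}

\begin{proof}
By Exhaustion we can assume that $\Omega$ is compact. The proof has two steps.

{\em Step 1.\/} We find a rational concave toric domain $X_{\widehat\Omega}$ with $\Omega\subset\widehat\Omega\subset3\Omega$.

Let $(x_0,y_0)\in\Omega$. By \eqref{eqn:interior} there is a rational point $(a,b)\in3\Omega$ with $a>2x_0$ and $b>2y_0$. The triangle $\{x/a+y/b\le1\}$ in the quadrant is contained in $3\Omega$, and it is a neighborhood of $(x_0,y_0)$ in the quadrant. Finitely many such triangles cover $\Omega$. Their union $\widehat\Omega$ is the region under a maximum of affine functions with rational slopes, as required.

{\em Step 2.\/} Let $T$ be a triangle of size $b$. The $x$-coordinates of its vertices are nonnegative, are not all equal, and differ by integer multiples of $b$. So some vertex has $x\ge b$, and likewise some vertex has $y\ge b$. The points of $T$ whose barycentric coordinates are all at least $1/6$ therefore satisfy $x,y\ge b/6$. These points fill a quarter of the area of $T$.

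Apply this to the triangles that Theorem~\ref{thm:weights} provides in $\widehat\Omega$. We get
\[
\sum_{b_i>18t}\frac{b_i^2}{2}\le4V_{\widehat\Omega}(3t)\le4V_{3\Omega}(3t)=36V_\Omega(t).
\]
By Monotonicity, Theorem~\ref{thm:weights}, \eqref{eqn:legendre} and \eqref{eqn:phi},
\[
c_k(X_\Omega)-18kt\le\sum_i\phi_{18t}(b_i)\le\frac{1}{18t}\sum_{b_i>18t}\frac{b_i^2}{2}\le\frac{2V_\Omega(t)}{t}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formula}.]
The upper bound follows from Lemma~\ref{lem:upper}. For the lower bound, let $s>c_k(Y)/k$. Lemma~\ref{lem:lower} gives $N_Y(s)<k$, and hence $V_Y(s)\le ks^2$. So the infimum is at most $2ks$. Now let $s$ decrease to $c_k(Y)/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}(a).]
Fix $s>0$ and put $k=N_X(s)$. Lemma~\ref{lem:lower}, and Lemma~\ref{lem:upper} with $t=s/36$, give
\[
ks\le c_k(X)\le c_k(Y)\le\frac{ks}{2}+\frac{72V_Y(s/36)}{s}.
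\]
Therefore $V_X(s)\le ks^2\le144V_Y(s/36)\le V_{36Y}(s)$.
\end{proof}

\section{The construction of the embeddings}
\label{sec:construction}

We now prove Theorem~\ref{thm:thick}(b). A monotone region has two arms, one along each axis, and the arm that holds most of the area may change from one scale to the next. We first show that, up to a constant, the region can be exchanged for a single row of squares of decreasing size. We then wind one such row through another. Each operation treats all scales at once, so the loss does not depend on the number of scales.

\subsection{Expanding embeddings}

For an open set $U\subset\R^2$, let
\[
D^*U=\{(q,p)\in U\times\R^2\mid|p|<1\},
\]
with the symplectic form $\sum_idq_i\wedge dp_i$. Both $D^*(\lambda U)$ and $U\times\{|p|<\lambda\}$ are symplectomorphic to $\lambda D^*U$.

Write $U\preceq U'$ if there is a smooth embedding $\psi:U\to U'$ with $|d\psi(v)|\ge|v|$ for all tangent vectors $v$. This relation is transitive, and it is preserved by scaling both sides. If $U\preceq U'$, then the cotangent lift $(q,p)\mapsto(\psi(q),(d\psi_q^{T})^{-1}p)$ is a symplectic embedding
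\[
D^*U\to D^*U'.
\]
This way of producing symplectic embeddings, and its use with long winding strips, is explained in the appendix of \cite{guth}. The next lemma is also standard.

\begin{lemma}
\label{lem:cotangent}
If $\Omega$ is a compact monotone region, then there are symplectic embeddings $X_\Omega\to D^*(2\op{int}\Omega)$ and $D^*(\op{int}\Omega)\to X_{2\Omega}$.
\end{lemma}

\begin{proof}
Given $A,\epsilon>0$, there is an area preserving embedding $\sigma$ of the disk $\{\pi|z|^2\le A\}$ into $(0,\infty)\times(0,1)$ whose first component is at most $\pi|z|^2+\epsilon$, see \cite{traynor} or \cite[\S3.1]{schlenk}. Take $A$ large and $\epsilon$ small. By \eqref{eqn:interior} and compactness, $\sigma\times\sigma$ maps $X_\Omega$ into $(2\op{int}\Omega)\times(0,1)^2$. A translate of $(0,1)^2$ lies in the unit disk, so this gives the first embedding.

For the second, $D^*(\op{int}\Omega)$ lies in $(\op{int}\Omega)\times(-1,1)^2$, which is symplectomorphic to $(2\op{int}\Omega)\times(0,1)^2$. Action-angle coordinates identify the latter set with an open subset of $X_{2\Omega}$.
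\end{proof}

\subsection{Chains of squares}

\begin{definition}
A {\em profile\/} is a sequence $n=(n_j)_{j\in\Z}$ of nonnegative integers which is positive exactly on a nonempty finite interval $j_0\le j\le J$. We call $2^{-j_0}$ its {\em top size\/} and $J$ its {\em depth\/}. Put
\[
L_j(n)=\sum_{i\le j}n_i2^{-i},\qquad A_j(n)=\sum_{i\le j}n_i4^{-i},
\]
and define an open subset of the $(s,u)$-plane by
\[
S(n)=\bigcup_{j=j_0}^J\left(0,L_j(n)\right)\times\left(-2^{-j-1},2^{-j-1}\right).
\]
\end{definition}

Thus $S(n)$ is the interior of a row of squares centered on the $s$-axis, in order of decreasing size, of which $n_j$ have side $2^{-j}$. The squares of side at least $2^{-j}$ have total length $L_j(n)$ and total area $A_j(n)$. If $n_j\le n_j'$ for all $j$, then $S(n)\subset S(n')$.

\begin{definition}
A {\em chain\/} with profile $n$ is a sequence of closed axis-parallel squares $Q_1,\ldots,Q_m$ with disjoint interiors and nonincreasing sides, such that:
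\begin{description}
\item{(a)} all sides are powers of $2$, and exactly $n_j$ squares have side $2^{-j}$;
\item{(b)} for $i<m$, some point $p_i$ is the midpoint of an edge of $Q_i$ and also of an edge of $Q_{i+1}$.
\end{description}
\end{definition}

\begin{lemma}
\label{lem:chain}
There is a universal constant $K\ge1$ such that for every chain with profile $n$,
\[
S(n)\preceq K\op{int}(Q_1\cup\cdots\cup Q_m).
\]
\end{lemma}

\begin{proof}
Fix two smooth embedded arcs of length $1$ in the unit square. The first is the segment joining the midpoints of two opposite edges. The second joins the midpoints of two adjacent edges, is straight and perpendicular to the boundary near its ends, and otherwise lies in the interior. Let $\gamma$ be either arc, parametrized by length, and let $\nu$ be its unit normal. If $\delta>0$ is small enough, then the map
\begin{equation}
\label{eqn:tube}
\psi(s,u)=\gamma(s)+\delta u\,\nu(s)
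\end{equation}
is injective on $[0,1]\times[-1/2,1/2]$, sends the points with $0<s<1$ into the open square, and satisfies $|d\psi(v)|\ge\delta|v|$. Fix such a $\delta<1$.

Now consider a chain. Since the interiors are disjoint, $Q_i$ and $Q_{i+1}$ lie on opposite sides of a line through $p_i$, and $p_{i-1}\ne p_i$. Choose further edge midpoints $p_0$ of $Q_1$ and $p_m$ of $Q_m$, again with $p_0\neq p_1$ and $p_{m-1}\neq p_m$. In $Q_i$, join $p_{i-1}$ to $p_i$ by a similar copy of one of the two arcs. These copies fit together into a smooth curve $\gamma$. Its parameter interval in $Q_i$ is the base of the $i$th square of $S(n)$.

Formula \eqref{eqn:tube} now defines a smooth map on $S(n)$. By scale invariance it satisfies $|d\psi(v)|\ge\delta|v|$. It maps the $i$th open square of $S(n)$ injectively into $\op{int}Q_i$. It maps the segment between the $i$th and $(i+1)$st squares injectively into the relative interior of $Q_i\cap Q_{i+1}$. All of these target sets are disjoint and lie in the interior of the union. So $\psi$ is an embedding, and we can take $K=1/\delta$.
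\end{proof}

\subsection{Straightening a monotone region}

Let $\Omega$ be a compact monotone region, and let $w=w(\Omega)$ be the largest number with $(w,w)\in\Omega$. For $u\ge0$ put
\[
I(u)=\{x-y\mid(x,y)\in\Omega,\ \min(x,y)=u\}.
\]
This is an interval, which shrinks as $u$ increases and is empty for $u>w$. Let $\ell(u)$ be its length. The change of coordinates $(x,y)\mapsto(x-y,\min(x,y))$ preserves area, so
\begin{equation}
\label{eqn:coarea}
V_\Omega(t)=\int_t^\infty\ell(u)\,du.
\end{equation}

We first put $\Omega$ inside a row of squares, by bringing its two arms together.

\begin{lemma}
\label{lem:source}
For every sufficiently large $J$ there is a profile $n$ of depth $J$ such that $\op{int}\Omega\preceq18S(n)$ and
\[
A_j(n)\le64V_\Omega(2^{-j-2})\qquad\text{for all }j\le J.
\]
\end{lemma}

\begin{proof}
Let $r=2^{-j_0}$ be the smallest power of $2$ with $r\ge w$. Take $J>j_0$ so large that $2^{-J}\ell(0)\le r^2/3$. Put $\ell_j=\ell(2^{-j-1})$ for $j_0\le j<J$, put $\ell_J=\ell(0)$, and define
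\[
n_j=\lceil2^j\ell_j\rceil+1,\qquad j_0\le j\le J.
\]
Note that $L_j(n)\ge r+\ell_j$ for these $j$.

{\em Step 1: The embedding.\/} The map $F(\rho e^{i\theta})=\rho e^{4i\theta}$ is a smooth embedding of the open quadrant, and $|dF(v)|\ge|v|$. Let $z=x+iy\in\op{int}\Omega$ and $t=\min(x,y)$. If $\alpha$ is the angle between $z$ and the nearer axis, then
\[
\big|F(z)-|z|\big|\le4\alpha|z|\le2\pi|z|\sin\alpha<7t.
\]
Also $|z|\le x+y\le\ell(t)+2t$.

Let $j$ be the largest integer with $j\le J$ and $t\le2^{-j}$. Then $j\ge j_0$ and $\ell(t)\le\ell_j$. Hence
\[
F(z)+8r\in(0,\ell_j+17r)\times(-7\cdot2^{-j},7\cdot2^{-j})\subset18S(n).
\]

{\em Step 2: The areas.\/} For $j<j_0$ we have $A_j(n)=0$, so let $j\ge j_0$. Since $\ell$ is nonincreasing, for $i<J$ we have
\[
2^{-i}\ell_i\le4\int_{2^{-i-2}}^{2^{-i-1}}\ell(u)\,du.
\]
By \eqref{eqn:coarea} and the choice of $J$,
\[
A_j(n)\le\sum_{i=j_0}^j\left(2^{-i}\ell_i+2\cdot4^{-i}\right)\le4V_\Omega(2^{-j-2})+3r^2.
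\]
Finally, $\Omega$ contains $[r/4,r/2]^2$, so $r^2\le16V_\Omega(r/4)\le16V_\Omega(2^{-j-2})$.
\end{proof}

Next we put a row of squares inside $\Omega$, by letting it choose an arm afresh at each scale.

\begin{lemma}
\label{lem:target}
Let $R=2^{-j_0}$ be the largest power of $2$ with $R\le w/4$. For every $J\ge j_0$ there is a profile $n$, with top size $R$ and depth $J$, such that $S(n)\preceq2K\op{int}\Omega$ and
\[
A_j(n)\ge\frac{1}{24}V_\Omega(2^{1-j})\qquad\text{for }j_0\le j\le J.
\]
\end{lemma}

\begin{proof}
The proof has three steps.

{\em Step 1.\/} Let $W=\{(s,u)\mid u>0,\ s\in I(u)\}$. We claim that $\op{int}W\preceq2\op{int}\Omega$.

The map $G(\rho e^{i\theta})=\rho e^{i\theta/2}$ is a diffeomorphism from the upper half-plane to the open quadrant, and $|dG(v)|\ge|v|/2$. So it is enough to show that $G(W)\subset\Omega$. Let $z=s+iu\in W$ and write $G(z)=x+iy$. Suppose that $s\ge0$; the other case is symmetric. Then $(s+u,u)\in\Omega$. We have $x\le|z|\le s+u$. Also $2xy=|z|u$ and $2x\ge|z|$, so $y\le u$. Thus $(x,y)\in\Omega$.

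{\em Step 2.\/} We build a chain in $W$ out of horizontal rows, one for each $j=j_0,\ldots,J$. Row $j$ consists of squares of side $2^{-j}$ in the rectangle
\[
I(2^{1-j})\times[2^{-j},2^{1-j}]\subset W.
\]
Since $2^{1-j}\le w/2$, the interval $I(2^{1-j})$ contains $[-w/2,w/2]$. Its length is therefore at least $4\cdot2^{-j}$.

Place the first square of row $j_0$ anywhere in its rectangle. For $j>j_0$, center the first square of row $j$ directly beneath the last square of row $j-1$. This is possible because $I(2^{2-j})\subset I(2^{1-j})$. From its first square, continue each row toward the more distant end of its rectangle, for as long as whole squares fit. Different rows occupy different heights, so the result is a chain. Its profile satisfies
\begin{equation}
\label{eqn:row}
n_j2^{-j}\ge\frac{\ell(2^{1-j})}{2}-\frac{2^{-j}}{2}\ge\frac{\ell(2^{1-j})}{4}.
\end{equation}
By Lemma~\ref{lem:chain} and Step 1, $S(n)\preceq2K\op{int}\Omega$.

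{\em Step 3.\/} Since $w<8R$, the intervals $[2^{1-i},2^{3-i}]$ with $j_0\le i\le j$ cover $[2^{1-j},w]$. So \eqref{eqn:coarea} and \eqref{eqn:row} give
\[
V_\Omega(2^{1-j})\le\sum_{i=j_0}^j6\cdot2^{-i}\ell(2^{1-i})\le24A_j(n).\qedhere
\]
\end{proof}

\subsection{Rearranging rows of squares}

The next lemma lets thin parts of the source use thick parts of the target.

\begin{lemma}
\label{lem:wind}
Let $n$ and $n'$ be profiles of depth $J$, with top sizes $r=2^{-j_0}$ and $R$ respectively. Suppose that $R\ge16r$, and that $A_{j-1}(n')\ge4A_j(n)$ for $j_0\le j\le J$. Then $S(n)\preceq KS(n')$.
\end{lemma}

\begin{proof}
{\em Step 1.\/} Let $\rho$ be a power of $2$. Suppose that $[s,s+2\rho]$ lies in the base of a single square of $S(n')$, of side $R'$. The {\em arch\/} of size $\rho$ over this interval consists of two adjacent columns, each of $R'/(2\rho)$ squares of side $\rho$, whose lowest squares are centered on the $s$-axis. We order these squares by going up the left column and down the right one. The arch lies in the closure of $S(n')$. Its area is $\rho R'$, which is half the area of the part of $S(n')$ over the interval.

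Starting at $s=0$, lay arches over consecutive intervals. Use arches of size $2^{-j_0}$ until they contain at least $n_{j_0}$ squares. Then use arches of size $2^{-j_0-1}$ until they contain at least $n_{j_0+1}$ squares, and so on down to size $2^{-J}$. Each arch begins and ends with a square centered on the axis. So if this process can be completed, it yields a chain whose profile $n''$ satisfies $n''_j\ge n_j$ for all $j$. Lemma~\ref{lem:chain} then gives $S(n)\subset S(n'')\preceq KS(n')$.

{\em Step 2.\/} We check that the process can be completed. Suppose that we have reached the point $s$ and need another arch of size $2^{-j}$. For each earlier size $2^{-i}$, we exceeded the required number of squares by at most one arch, which has area at most $2^{-i}R$. So the arches laid so far have total area at most $A_j(n)+2rR$. The part of $S(n')$ to the left of $s$ therefore has area at most
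\[
2A_j(n)+4rR\le\frac12A_{j-1}(n')+\frac14R^2<A_{j-1}(n').
\]
Hence $s<L_{j-1}(n')$. Now $s$ is a multiple of $2^{1-j}$, and so are the endpoints of the bases of all squares of $S(n')$ over $[0,L_{j-1}(n')]$. Thus $[s,s+2^{1-j}]$ lies in the base of one square, and the arch exists.
\end{proof}

To handle disconnected sources, we merge several rows into one. Here the rows are separated in the momentum direction, so the map is not a cotangent lift.

\begin{lemma}
\label{lem:merge}
Let $n^1,\ldots,n^m$ be profiles of the same depth $J$, and let $n$ be their sum. Then there is a symplectic embedding $\coprod_iD^*S(n^i)\to D^*(4S(n))$.
\end{lemma}

\begin{proof}
Since the depths agree, $n$ is a profile. Write $L_j=L_j(n)$. There are smooth positive functions $\theta_1,\ldots,\theta_m$ on $[0,2L_J]$, with sum $1$, such that
\begin{equation}
\label{eqn:theta}
\int_0^{2L_j}\theta_i\ge L_j(n^i)\qquad\text{for all }i,j.
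\end{equation}
Indeed, the step function equal to $n^i_j/n_j$ on $(2L_{j-1},2L_j)$ has integral $2L_j(n^i)$ over $[0,2L_j]$. These step functions have sum $1$, and we approximate them in $L^1$.

Let $\sigma_i$ be the inverse of the function $\sigma\mapsto\int_0^\sigma\theta_i$. Write $(p_s,p_u)$ for the momenta conjugate to $(s,u)$. On $D^*S(n^i)$, keep $(u,p_u)$ fixed and send
\[
(s,p_s)\longmapsto\left(\sigma,\;-1+2\sum_{l<i}\theta_l(\sigma)+(p_s+1)\theta_i(\sigma)\right),\qquad\sigma=\sigma_i(s).
\]
This map is injective and has Jacobian $1$, so we obtain a symplectic embedding. For fixed $\sigma$, different values of $i$ use disjoint subintervals of $(-1,1)$, so the images are disjoint. By \eqref{eqn:theta}, if $s<L_j(n^i)$ then $\sigma<2L_j$. Hence all the images lie in $2S(n)\times\{|p|<2\}$, which is symplectomorphic to $D^*(4S(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}(b).]
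Write $X=\coprod_iX_{\Omega_i}$. Apply Lemma~\ref{lem:source} to each $\Omega_i$, with a common depth $J$, to get profiles $n^i$. Let $n$ be their sum, and let $r=2^{-j_0}$ be its top size. Then
\[
0<A_j(n)\le64V_X(2^{-j-2})\le64V_Y(2^{-j-2}),\qquad j_0\le j\le J.
\]
Intersect the region of $Y$ with a large square $[0,M]^2$. This gives a compact monotone region $\Omega$ with $X_\Omega\subset Y$ and
\begin{equation}
\label{eqn:compare}
0<A_j(n)\le128V_\Omega(2^{-j-2}),\qquad j_0\le j\le J.
\end{equation}
The case $j=j_0$ shows that $w(\Omega)>r/4$.

Now apply Lemma~\ref{lem:target} to $\Omega'=256\,\Omega$ to get a profile $n'$ of depth $J$. Since $w(\Omega')>64r$, its top size is at least $16r$. By \eqref{eqn:compare}, for $j_0\le j\le J$ we have
\[
A_{j-1}(n')\ge\frac{V_{\Omega'}(2^{2-j})}{24}=\frac{2^{16}}{24}V_\Omega(2^{-j-6})\ge\frac{2^{16}}{24\cdot128}A_j(n)\ge4A_j(n).
\]
So Lemma~\ref{lem:wind} applies to $n$ and $n'$. Lemmas~\ref{lem:cotangent}, \ref{lem:source}, \ref{lem:merge}, \ref{lem:wind}, \ref{lem:target} and \ref{lem:cotangent}, in this order, give symplectic embeddings
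\[
\begin{split}
X&\to\coprod_iD^*(2\op{int}\Omega_i)\to\coprod_iD^*(36S(n^i))\to D^*(144S(n))\\
&\to D^*(144KS(n'))\to D^*(288K^2\op{int}\Omega')\to X_{576K^2\Omega'}.
\end{split}
\]
Thus we can take $C_1=576\cdot256K^2$.
\end{proof}

\section{Ball packings}
\label{sec:packing}

\subsection{Packings of a single ball}

\begin{definition}
A list of positive numbers $a_1\ge\cdots\ge a_m$ is {\em admissible for $b$\/} if either $m=1$ and $a_1\le2b$, or else $m\ge2$ and
\[
a_1+a_2\le2b,\qquad\sum_ia_i^2\le3b^2.
\]
\end{definition}

\begin{lemma}
\label{lem:admissible}
If the list is admissible for $b$ and $\mu>2b$, then $\coprod_iB(a_i)$ symplectically embeds into $\op{int}B(\mu)$.
\end{lemma}

\begin{proof}
The case $m=1$ is clear. For $m\ge2$ we use the solution of the packing problem for the four-ball \cite{mp,biran}, see \cite[\S1.2]{ms}. It implies that an embedding exists provided that $\sum_ia_i^2<\mu^2$, and that $\sum_ie_ia_i<d\mu$ for all integers $d\ge1$ and $e_i\ge0$ with $\sum_ie_i^2=d^2+1$.

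The volume condition holds. When $d=1$, the second condition follows from $a_1+a_2<\mu$. When $d\ge2$, the Cauchy-Schwarz inequality gives
\[
\sum_ie_ia_i\le\sqrt{3(d^2+1)}\,b\le2db<d\mu.\qedhere
\]
\end{proof}

\subsection{Distributing the balls}

\begin{proof}[Proof of Theorem~\ref{thm:packing}.]
The proof has three steps.

{\em Step 1: Reduction to a union of balls.\/} Let $Y=X_\Omega$ be concave and let $\kappa>1$. The complement of $\kappa\Omega$ in the quadrant is convex. So by \eqref{eqn:interior}, each point of $\Omega$ is strictly separated from this complement by a line of negative rational slope. Finitely many such lines define a rational concave region $\widehat\Omega$ with $\Omega\subset\widehat\Omega\subset\kappa\Omega$. By Theorem~\ref{thm:weights}, there is a finite union of balls whose ECH capacities are at least those of $Y$, and whose interior symplectically embeds into $\kappa Y$.

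Since $\kappa$ is arbitrary, we may assume that $Y=\coprod_{j=1}^mB(b_j)$. By Lemma~\ref{lem:admissible}, it is then enough to divide the $a_i$ into lists, the $j$th of which is empty or admissible for $b_j$.

{\em Step 2: The division.\/} Order both the $a_i$ and the $b_j$ from largest to smallest. We use the ``next fit'' rule from bin packing. Add $a_1,a_2,\ldots$ to the first list as long as it stays admissible. When a number is rejected, close that list, and continue with this number and the next list.

Suppose that all lists are closed while some numbers remain. Let $a$ be the first of these, and put $t=a/2$. We claim that for each $b=b_j$,
\begin{equation}
\label{eqn:bin}
\sum_{a_i\text{ in list }j}\phi_t(a_i)\ge\phi_t(b).
\end{equation}
Let $a'$ be the number whose rejection closed list $j$. There are three cases.

If the list is empty, then $a'>2b$. All later lists also reject $a'$, so $a'=a$. Hence $b<t$ and $\phi_t(b)=0$.

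If the list contains a number that is at least $b$, then \eqref{eqn:bin} holds because $\phi_t$ is nonnegative and nondecreasing.

Otherwise the list is nonempty, and its entries and $a'$ are all less than $b$. Then $a'$ was rejected because of the sum of squares, so the entries satisfy $\sum a_i^2>3b^2-(a')^2>2b^2$. Each entry is at least $a=2t$. By \eqref{eqn:phi},
\[
\sum\phi_t(a_i)\ge\sum\frac{a_i^2}{4t}>\frac{b^2}{2t}\ge\phi_t(b).
\]

This proves \eqref{eqn:bin}. Since $a$ is in no list and $\phi_t(a)>0$, we conclude that $\sum_i\phi_t(a_i)>\sum_j\phi_t(b_j)$. By \eqref{eqn:legendre}, this contradicts the hypothesis on ECH capacities.

{\em Step 3: Optimality.\/} Let $Y$ consist of $m$ copies of $B(1)$, and let $X$ consist of $m+1$ copies of $B(m/(m+1))$. In \eqref{eqn:balls} for $X$, discarding the smallest $d_i$ retains at least the fraction $m/(m+1)$ of $\sum_id_i$. Hence $c_k(X)\le c_k(Y)$ for all $k$. On the other hand, a symplectic embedding $X\to\lambda Y$ sends two balls into the same component. Gromov's two-ball theorem \cite{gromov} then gives $\lambda\ge2m/(m+1)$, and this tends to $2$ as $m\to\infty$.
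\end{proof}

\end{document}
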